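\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,times,algorithm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\polylog}{\operatorname{polylog}}
\newcommand{\defn}[1]{\textbf{\textit{#1}}}
\newcommand{\myparagraph}[1]{\medskip\noindent\textbf{#1.}}

\title{Cluster Decomposition for\\ Work-Efficient Parallel Depth-First Search}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Depth-first search (DFS) takes linear time sequentially, but it has resisted
efficient implementation in parallel, in external memory, and on streams. The
known parallel algorithms need either large polynomial work or about $\sqrt n$
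depth. We give a deterministic algorithm that computes a DFS tree of an
undirected graph with $n$ vertices and $m$ edges in $m\polylog n$ work and
$\polylog n$ depth. Our starting point is the decomposition of a
bounded-degree graph into small connected clusters, which Ben-David et al.\
used to save writes. We use the clusters to join many paths at once, and we
extend the method to arbitrary degrees with a low-degree hierarchy that can be
built in parallel. The same algorithm computes a DFS tree in
$(1+m/B)\polylog n$ I/Os with block size $B$, and in $\polylog n$ passes of
the semi-streaming model.
\end{abstract}

\section{Introduction}\label{sec:intro}

The cost of processing a large graph is often determined by the depth of a
parallel computation, the number of blocks moved from disk, or the number of
passes over a stream of edges. Under each of these measures a spanning tree
can be found at nearly optimal cost. No comparable result has been known for
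a depth-first search (DFS) tree, although the two problems have the same
sequential complexity. The difficulty is that each decision of the search
depends on all the vertices visited before it. Reif~\cite{Reif} showed that
this dependence is real if the adjacency lists must be followed in the given
order, since the problem is then P-complete.

When any DFS tree is acceptable, earlier work offers a choice between work
and depth. Aggarwal and Anderson~\cite{AA} achieved polylogarithmic depth by
a reduction to minimum-weight matching, which takes large polynomial work.
Ghaffari, Grunau and Qu~\cite{GGQ} achieved near-linear work, with depth
$\Ot(\sqrt n)$.\footnote{The notation $\Ot(\cdot)$ hides factors
polylogarithmic in $n$.} This leaves the following question: \defn{Can a DFS
tree be computed with near-linear work and polylogarithmic depth at the same
time?}

In this paper we answer the question affirmatively for undirected graphs, and
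we do so without randomness. Table~\ref{tbl:results} compares our bounds with
the best earlier ones known to us.

\begin{table}[t]
\centering\small
\begin{tabular}{l|cc|c|c}\toprule
 & \multicolumn{2}{c|}{Parallel} & External memory & Semi-streaming\\
 & Work & Depth & I/Os & Passes\\ \midrule
Prior work & $\operatorname{poly}(n)$ & $\polylog n$ \cite{AA}$^\dag$
 & $O((n+m/B)\log n)$ \cite{BGVW} & $\Ot(\sqrt n)$ \cite{CFHT}\\
 & $\Ot(m)$ & $\Ot(\sqrt n)$ \cite{GGQ}$^\dag$ & & \\
Ours [\S\ref{sec:dfs}] & $\Ot(m)$ & $\polylog n$ & $\Ot(1+m/B)$ & $\polylog n$\\
\bottomrule
\end{tabular}
\caption{Cost of computing a DFS tree of a connected undirected graph
($n$ vertices, $m$ edges, block size $B$, $\dag$ = randomized). All of our
bounds are deterministic.}\label{tbl:results}
\end{table}

\myparagraph{Near-linear work and polylogarithmic depth}
As in~\cite{AA}, we look for a few vertex-disjoint paths whose removal leaves
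no component with more than $n/2$ vertices. We start with many paths and
repeatedly join them. The expensive part is to find many vertex-disjoint
connections at once.

Our tool for this is the $k$-decomposition of Ben-David et
al.~\cite{implicit}. They cut a bounded-degree tree into connected clusters
of controlled size by recursively adding centers, and then treat each cluster
separately. We measure the size of a cluster by the number of paths attached
to it. A cluster with two attached paths supplies one connection, and
different clusters cannot interfere. This replaces the matching computation,
provided that the connections can be routed in a subgraph of low degree.

Vertices of high degree cause two further problems. First, a suitable
low-degree subgraph need not exist. We show how to find one that serves its
purpose except at a small set of vertices, which we call \emph{hubs}
(Section~\ref{sec:unbounded}). Second, a path whose end leads only to hubs
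must back up, and the vertices it gives up may reconnect a large component.
We let all paths find their stopping points by a simultaneous binary search.
We then show that the hubs that matter are either very few, or can mostly be
used to join paths themselves (Section~\ref{sec:sep}). This gives our main
result.

\begin{theorem}\label{thm:main}
Given a connected undirected graph with $n$ vertices and $m$ edges and a root
vertex, a DFS tree with that root can be computed deterministically with
$m\log^{O(1)}n$ work and $\log^{O(1)}n$ depth.
\end{theorem}

\myparagraph{Few I/Os and few passes}
On sparse graphs that are much larger than main memory, the known
external-memory DFS algorithms spend $\Omega(1)$ I/Os per vertex, and so gain
nothing from large blocks. The best known semi-streaming algorithm makes
$\Ot(\sqrt n)$ passes. Our algorithm reads the edges only through a few simple
subroutines, and it carries over to both models.

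\begin{theorem}\label{thm:models}
A DFS tree of a connected undirected graph, with a given root, can be computed
deterministically (a) in $\Ot(1+m/B)$ I/Os in external memory, and (b) in
$\log^{O(1)}n$ passes over a stream of its edges, using $\Ot(n)$ memory.
\end{theorem}

The exponents of the logarithms are large, and we have not tried to reduce
them.

\section{Preliminaries and Related Work}\label{sec:prelim}

Let $G=(V,E)$ be a simple connected undirected graph with $n$ vertices and $m$
edges, and let $\ell=\lfloor\log_2 n\rfloor+1$, so that $2^\ell>n$. A path may
consist of a single vertex. Two disjoint vertex sets are \defn{adjacent} if an
edge joins them. A rooted spanning tree is a \defn{DFS tree} if every edge of
$G$ joins a vertex to one of its ancestors. These are exactly the trees
produced by DFS under some ordering of the adjacency lists.

\myparagraph{Computation models}
We use the PRAM and count work and depth. Its standard variants differ by
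logarithmic factors, which do not affect our statements. We call a procedure
\defn{efficient} if it is deterministic, has $\log^{O(1)}n$ depth, and its work
and space exceed its input size by at most a factor $\log^{O(1)}n$. Sorting,
prefix sums, connected components and spanning forests are efficient. So are
rooting a forest, computing depths and subtree sums, and extracting the path
between two given vertices in each tree~\cite{JaJa,SV,TV}. We need one more
primitive, which is proved in Appendix~\ref{sec:matching} by standard methods.

\begin{lemma}\label{lem:matching}
Given a list of hyperedges, each with at most $\log^{O(1)}n$ vertices, a
maximal set of pairwise disjoint hyperedges can be found efficiently.
\end{lemma}

In the external-memory model~\cite{AV}, an I/O moves $B$ consecutive words
between disk and a memory that holds at least a constant number of blocks. In
the semi-streaming model the edges arrive in arbitrary order in each pass, and
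the memory has size $\Ot(n)$.

\myparagraph{Related work}
The reduction from DFS to path separators, and the division of the paths into
long and short ones, are due to Aggarwal and Anderson~\cite{AA}. We follow
this framework, as do the algorithm of~\cite{GGQ} and the earlier
deterministic $\Ot(\sqrt n)$-depth algorithm of Goldberg, Plotkin and
Vaidya~\cite{GPV}. Derandomizing the matching subroutine, in the line of
Fenner, Gurjar and Thierauf~\cite{FGT}, addresses the randomness
of~\cite{AA} but not its work. Theorem~\ref{thm:main} places the problem in NC
without weighted matchings or flows. That low degree helps in building paths
was observed by Anderson and Mayr~\cite{AM} for the maximal path problem. For
DFS in external memory see~\cite{Chiang,BGVW,IJT}, and for streams
see~\cite{KM,CFHT}.

From Ben-David et al.~\cite{implicit} we take the cluster decomposition and
its construction by secondary centers. Their application is to connectivity
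oracles with few writes, and we do not use their write bounds. They handle
high degrees by replacing a vertex with a tree of virtual nodes. This does not
help here, because disjoint paths through that tree would share a real vertex.

Our replacement is a variant of the low-degree hierarchy of Duan and
Pettie~\cite{DP}, who built it sequentially from the algorithm of F\"urer and
Raghavachari~\cite{FR}. Long and Saranurak~\cite{LS} gave an almost-linear-time
construction using expander decompositions. Our construction is different.
Its first level resembles the combination of Bor\r{u}vka steps and matchings in
Dinitz et al.~\cite{DHIN}. Lemma~\ref{lem:hubs} is an approximate form of the
crown reduction from kernelization~\cite{CFJ}.

\section{Decomposition of Bounded-Degree Graphs}\label{sec:clusters}

Fix a rooted spanning forest of a graph $J$, and a set of \defn{centers} that
includes the roots. As in~\cite{implicit}, let $\rho(v)$ be the first center on
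the tree path from $v$ to its root. The vertices with the same value of $\rho$
form a \defn{cluster}, which is a subtree of the forest. In our application
some vertices are \defn{marked}, and we control the number of marks in each
cluster.

\begin{lemma}\label{lem:clusters}
Let $J$ have maximum degree at most $\Delta$, where $2\le\Delta\le\log^{O(1)}n$,
and let every marked vertex have degree one. Centers can be chosen efficiently
so that, in each component with at least two marks, every cluster has between
$2$ and $2\Delta$ marks.
\end{lemma}

\begin{proof}
Start with the roots as the only centers. Consider a cluster with $w>2\Delta$
marks. It has a vertex $z$ whose removal leaves branches with at most $w/2$
marks each. The vertex $z$ is unmarked, since removing a marked vertex leaves a
single branch with $w-1>w/2$ marks. Hence some branch has between $w/\Delta$
and $w/2$ marks. The tree edge from $z$ to this branch has at least
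$w/\Delta>2$ marks on each side.

We find an edge with this property using subtree sums, and make its lower
endpoint a secondary center. Both new clusters have at most $(1-1/\Delta)w$
marks. Splitting all oversized clusters in parallel, we finish in
$O(\Delta\log n)$ rounds.
\end{proof}

\begin{corollary}\label{cor:connect}
In the setting of Lemma~\ref{lem:clusters}, let some unmarked vertices be
called targets. Suppose there are $s$ marks, and each is connected in $J$ to
another mark or to a target. Then we can efficiently find at least
$s/(2\Delta)$ vertex-disjoint paths, each leading from a mark to another mark
or a target, with no mark or target in its interior.
\end{corollary}

\begin{proof}
In each cluster with at least two marks, take the tree path between two of
them. In each component with exactly one mark, take a tree path from that mark
to a target. Stop every path at its first target, if it has one. Marks have
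degree one, so they are never interior. Each path accounts for at most
$2\Delta$ marks.
\end{proof}

\section{Decomposition of Unbounded-Degree Graphs}\label{sec:unbounded}

This section supplies the low-degree graphs to which we apply
Corollary~\ref{cor:connect}.

\begin{definition}[leveling, core]
A \defn{leveling} of a graph $F$ gives each vertex a level in
$\{0,\dots,h-1\}$, where $h\le\ell$. We write $F_{<j}$ and $F_{\le j}$ for the
subgraphs induced by the vertices of level less than $j$ and at most $j$. A
\defn{core} is a nonempty set that consists of all the level-$j$ vertices of
one component of $F_{\le j}$, for some $j$.
\end{definition}

The cores partition $V(F)$. A core need not induce a connected subgraph. The
main result of this section is that all cores can be connected at once using
few edges at each vertex.

\begin{theorem}\label{thm:backbone}
For any graph $F$ with at most $n$ vertices, we can efficiently compute a
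leveling and a subgraph $H$ of $F$ with maximum degree at most $9\ell^3$, such
that every core lies within one component of $H$.
\end{theorem}

We call $H$ the \defn{backbone}. We first show how to attach outside vertices
to the cores of an arbitrary leveling. The same procedure then builds the
backbone one level at a time.

\subsection{Bundles}

Consider a bipartite graph between \emph{terminals} and \emph{sites}. A
\defn{$q$-bundle} at a site is a set of $q$ terminals adjacent to it.

\begin{lemma}\label{lem:bundles}
For $q\le\log^{O(1)}n$, we can efficiently find pairwise disjoint $q$-bundles
with whichever of the following guarantees we choose:
\begin{enumerate}
\item[(a)] every site is left with fewer than $q$ unbundled neighbors;
\item[(b)] every site has at most one bundle, and every site without a bundle
is left with fewer than $q$ unbundled neighbors.
\end{enumerate}
\end{lemma}

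\begin{proof}
For (a), we work in rounds. Each site with $t\ge q$ unbundled neighbors
proposes $\lfloor t/q\rfloor$ disjoint $q$-sets of them. We accept a maximal
disjoint family of proposals by Lemma~\ref{lem:matching}. Every proposal then
contains a bundled terminal, so the site loses at least
$\lfloor t/q\rfloor\ge t/(2q)$ unbundled neighbors. Thus $O(q\log n)$ rounds
suffice.

For (b), we add the site itself to each of its proposals, and a site stops
proposing once it has a bundle. The same decrease holds for every site that
remains without a bundle.
\end{proof}

\subsection{Linking Terminals to Cores}

A \defn{linking instance} consists of a leveled graph $F$, a set $U$ of
\defn{terminals}, and a set $Y$ of \defn{targets}. Terminals and targets are
new vertices. They may have edges to $F$, and there may be edges between $U$
and $Y$. A target may be \defn{owned} by one terminal. It is \defn{foreign} to
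every terminal that does not own it.

\begin{lemma}\label{lem:link}
Let $2\le\lambda\le\Lambda\le\log^{O(1)}n$ be integers. We can efficiently
compute a set $C\subseteq V(F)\cup Y$ and, for some of the terminals, a path
called a \defn{link}, which starts at the terminal and has its interior in
$F$, such that:
\begin{enumerate}
\item[(L1)] $|C|\le|U|/\Lambda$;
\item[(L2)] each link ends either at a foreign target, or in a core in which at
least $\lambda$ links end;
\item[(L3)] in the union of the links, each linked terminal has degree one, and
every vertex has degree at most $\Lambda+2\lambda\ell$;
\item[(L4)] each component of $F-C$ is adjacent to fewer than $\lambda$
unlinked terminals;
\item[(L5)] if a path leads from an unlinked terminal to a foreign target $y$
and has its interior in $F-C$, then $y\in C$.
\end{enumerate}
\end{lemma}

We give the targets level $h$ and process the levels in increasing order. In
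stage $j$, an unlinked terminal \defn{sees} a level-$j$ vertex $y\notin C$ if
some path from the terminal to $y$ has its interior in $F_{<j}-C$. The interior
may be empty. A terminal never sees a target that it owns. It sees a core if it
sees a vertex of that core. Algorithm~\ref{alg:link} gives the procedure, and
every link follows a path that witnesses this relation.

\begin{algorithm}[t]
\caption{Linking terminals}\label{alg:link}
Start with $C=\emptyset$ and no links. For $j=0,1,\dots,h$:
\begin{enumerate}
\item Apply Lemma~\ref{lem:bundles}(b) with $q=\Lambda$ to the unlinked
terminals and the level-$j$ vertices they see. For each vertex $y$ that gets a
bundle, link the terminals of the bundle to $y$, and add $y$ to $C$.
\item If $j<h$, apply Lemma~\ref{lem:bundles}(a) with $q=\lambda$ to the
remaining unlinked terminals and the level-$j$ cores they still see. Link each
bundled terminal to a vertex that it sees in the core of its bundle.
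\item If $j=h$, link each remaining unlinked terminal that still sees a target
to one such target.
\end{enumerate}
\end{algorithm}

\begin{proof}[Proof of Lemma~\ref{lem:link}]
We claim that at the start of stage $j$,
\begin{equation}\label{eq:inv}
\text{each component of $F_{<j}-C$ is adjacent to fewer than $\lambda$
unlinked terminals.}
\end{equation}
This is vacuous for $j=0$. Assume it for some $j<h$, and let $D$ be a component
of $F_{\le j}-C$ after stage $j$. The stage adds only level-$j$ vertices to
$C$. So if $D$ has no level-$j$ vertex, then it is a component of $F_{<j}-C$,
and we are done. Otherwise the level-$j$ vertices of $D$ belong to a single
core. An unlinked terminal adjacent to $D$ sees this core, as we can walk in
$D$ up to the first level-$j$ vertex. Step 2 leaves fewer than $\lambda$ such
terminals. This proves~\eqref{eq:inv}, and the case $j=h$ gives (L4).

Each vertex added to $C$ uses up $\Lambda$ terminals, which gives (L1).
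Property (L2) holds because every bundle has at least $\lambda$ terminals.
Step 3 gives (L5).

For (L3), a vertex is the end of at most $\Lambda$ links. Indeed, either it
gets one bundle in Step 1 and is never seen again, or fewer than $\Lambda$
unlinked terminals see it after Step 1. The interior of a link made in stage
$j$ lies in one component of $F_{<j}-C$, which is adjacent to its terminal.
By~\eqref{eq:inv}, a vertex is therefore interior to fewer than $\lambda$ links
per stage, and this can happen in at most $\ell$ stages.

Finally, we compute who sees whom from the components of $F_{<j}-C$ and their
lists of adjacent unlinked terminals. By~\eqref{eq:inv}, each edge produces at
most $\lambda$ pairs. The links through a component are extracted from a
spanning tree of it, in fewer than $\lambda$ batches. So every stage is
efficient.
\end{proof}

\subsection{Building the Backbone}

\begin{proof}[Proof of Theorem~\ref{thm:backbone}]
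We construct sets $X_0=V(F),X_1,X_2,\dots$, which need not be nested, and we
add edges to an initially empty $H$. We ensure that $|X_{j+1}|\le|X_j|/2$ and
that
\begin{equation}\label{eq:level}
\text{any two vertices of $X_j$ that are connected in $F-X_{j+1}$ are connected
in $H$.}
\end{equation}

Suppose that $X_0,\dots,X_j$ have been built, with~\eqref{eq:level} holding for
all indices less than $j$. Give each vertex $v$ of $F-X_j$ the level
$\max\{i<j: v\in X_i\}$. A path in $F-X_j$ that uses only levels at most $i$
avoids $X_{i+1}$. By~\eqref{eq:level}, every core of this leveling lies within
one component of $H$. Since $X_\ell=\emptyset$, this observation proves the
connectivity claim of the theorem when we reach an empty $X_j$.

For nonempty $X_j$ we build $X_{j+1}$ as follows, starting from the empty set.
We maintain a partition of $X_j$ into \emph{groups}, each lying within one
component of $H$. Initially the groups are single vertices and all are
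\emph{active}. In each round we apply Lemma~\ref{lem:link} to $F-X_j$ with
$\lambda=2$ and $\Lambda=4$. The targets are the vertices of the active groups.
There is one terminal for each active group. It owns the vertices of the group
and is adjacent to all their neighbors among the targets and in $F-X_j$.

We add the resulting set $C$ to $X_{j+1}$. We add each link to $H$, as a path
of $F$ that starts at a vertex of its group. We merge two groups if the link of
one ends in the other, or if their links end in the same core. In both cases
they are now connected in $H$. A group that takes part in no merge becomes
inactive. By (L2), such a group was unlinked.

The number of active groups at least halves in each round. Hence there are at
most $\ell$ rounds, and (L1) gives
$|X_{j+1}|\le(1+\frac12+\frac14+\cdots)|X_j|/4\le|X_j|/2$. By (L3), a round
raises any degree in $H$ by at most $(4+4\ell)+1\le9\ell$, where the last unit
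is for the first edge of a link. There are at most $\ell^2$ rounds over all
levels, which gives the degree bound.

It remains to prove~\eqref{eq:level}. By splitting a path at its vertices in
$X_j$, it suffices to consider $u,v\in X_j$ joined by a path of $F-X_{j+1}$
with no interior vertex in $X_j$. Suppose they end in different groups.
Consider the first round in which one of these two groups, say that of $u$,
becomes inactive. In that round the group of $u$ is unlinked, $v$ is a foreign
target, and the path avoids $C\subseteq X_{j+1}$. This contradicts (L5).
\end{proof}

\section{Path Separators}\label{sec:sep}

A \defn{separator} is a family $Q$ of vertex-disjoint paths of $G$ such that
every component of $G-V(Q)$ has at most $n/2$ vertices. Our goal in this
section is the following.

\begin{theorem}\label{thm:sep}
A separator with fewer than $20$ paths can be computed efficiently.
\end{theorem}

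Throughout the section we use the parameters
\[
\lambda=8\ell,\qquad \mu=\lambda\ell,\qquad \Lambda=384\ell^3,\qquad
\Delta=409\ell^3,\qquad \theta=\frac1{512\,\ell^2\Delta}.
\]

\subsection{The Classic Operations}

Let $Q$ be a separator and let $F=G-V(Q)$. The paths of $Q$ are divided into a
set $L$ of $p\ge1$ \defn{long} paths and a set of \defn{short} paths. These
names describe roles and say nothing about length. We number the vertices of
each long path $1,2,\dots$ from an arbitrary end.

A \defn{connector} is a path with interior in $F$ that starts on a long path
and ends on another path of $Q$. An endpoint of a connector on a long path is
called an \defn{exit}. Connectors are \defn{disjoint} if they share no vertex
and no two have endpoints on the same path of $Q$. We use three operations.
\begin{itemize}
\item \textbf{Join.} Given a connector between two long paths, release the
vertices that precede the exit on each of them. What remains forms one long
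path together with the connector.
\item \textbf{Absorb.} Given a connector from a long path to a vertex $y$ of a
short path, release the vertices that precede the exit. Extend the long path
along the connector to $y$, and then along the larger side of the short path.
The short path keeps at most half of its vertices, and disappears if it keeps
none.
\item \textbf{Drop.} Release an entire long path.
\end{itemize}
Operations on disjoint connectors can be performed simultaneously. We also
allow a vertex of $F$ to become a new one-vertex short path. The next lemma
says that many operations are always possible, at the price of few new paths.

\begin{lemma}\label{lem:step}
We can efficiently compute one of the following:
\begin{enumerate}
\item[(a)] a separator with at most $2p$ paths; or
\item[(b)] a separator obtained from $Q$ by $d$ joins and drops, $b$ absorptions,
and the addition of $u$ one-vertex short paths, where
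\[
d+b\ge\tfrac23\theta p\qquad\text{and}\qquad u\le\frac d2+\frac b{128\ell}.
\]
\end{enumerate}
\end{lemma}

The next three subsections prove this lemma.

\subsection{Choosing the Prefixes}

We first choose for each long path $a$ a possibly empty prefix $P_a$. Only
vertices of these prefixes will be released. Algorithm~\ref{alg:prefix} finds
the prefixes by binary search, together with a set $C$ of vertices and short
paths. We call the vertices of $F$ in $C$ \defn{hubs}, and the components of
$F-C$ \defn{pieces}. The algorithm does not change $Q$ or $F$.

\begin{algorithm}[t]
\caption{Choosing prefixes}\label{alg:prefix}
\begin{enumerate}
\item Compute a leveling and backbone $H$ of $F$ by Theorem~\ref{thm:backbone}.
Set $t_a=0$ for all $a\in L$.
\item For rounds $i=\ell-1,\ell-2,\dots,0$:
\begin{enumerate}
\item The \emph{window} of $a$ consists of its vertices, if any, in positions
$t_a+1,\dots,t_a+2^i$.
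\item Apply Lemma~\ref{lem:link} to $F$ with parameters $\lambda,\Lambda$. Each
long path is a terminal, adjacent to the neighbors of its window in $F$. Each
short path is an unowned target, adjacent to the neighbors of its vertices in
$F$. Let $C_i$ be the resulting set.
\item For each unlinked $a$, increase $t_a$ by $2^i$.
\end{enumerate}
\item Let $P_a$ consist of the vertices of $a$ in positions at most $t_a$, and
let $C=\bigcup_i C_i$.
\end{enumerate}
\end{algorithm}

\begin{lemma}\label{lem:prefix}
Algorithm~\ref{alg:prefix} is efficient, and its output satisfies the
following.
\begin{enumerate}
\item[(P1)] $|C|\le\ell p/\Lambda$.
\item[(P2)] Each piece is adjacent to at most $\mu$ prefixes.
\item[(P3)] If a piece is adjacent to a prefix, then every short path adjacent
to that piece is in $C$.
\item[(P4)] Let $A\subseteq L$ have $|A|\ge7p/8$. Either at least $p/4$ paths of
$A$ equal their prefixes, or we can efficiently find at least
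$p/(4\ell\Delta)$ disjoint connectors such that every exit lies on a path
$a\in A$ and is preceded only by vertices of $P_a$.
\end{enumerate}
\end{lemma}

\begin{proof}
The prefix $P_a$ is the union of the windows of $a$ over the rounds in which
$a$ was unlinked. Each piece lies within a component of $F-C_i$ for every $i$.
Applying (L1), (L4) and (L5) to each of the $\ell$ rounds gives (P1), (P2) and
(P3), respectively.

We turn to (P4). A path that is never linked ends with $t_a=2^\ell-1\ge n$, so
it equals its prefix. We may therefore assume that at least $5p/8$ paths of $A$
are linked in some round. For such a path $a$, consider the last round in which
it is linked, and call the link from that round its \emph{last link}. Let this
be round $i$, and let $t$ be the value of $t_a$ at that time. The link starts
at a position at most $t+2^i$. The remaining rounds increase $t_a$ to
$t+2^i-1$. Hence every vertex that precedes the start of the last link is in
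$P_a$.

Call $a\in A$ \emph{lonely} if its last link, made in round $i$, ends in a core
that receives no other last link of a path of $A$ in round $i$. By (L2), at
most $p/\lambda$ cores receive links in any one round. So at most
$\ell p/\lambda=p/8$ paths are lonely. At least $p/2$ paths of $A$ have a last
link and are not lonely. We choose a round in which at least $p/(2\ell)$ of
them made their last links, and mark all the non-lonely paths of $A$ that did
so.

Let $J$ be the union of $H$ and the last links of the marked paths, with long
and short paths still represented by terminals and targets. By
Theorem~\ref{thm:backbone} and (L3), the maximum degree of $J$ is at most
$9\ell^3+\Lambda+2\lambda\ell\le\Delta$, and the marks have degree one. The link
of each mark ends at a target, or in the same core as the link of another mark.
In the second case the backbone connects the two links.
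Corollary~\ref{cor:connect} now gives at least $p/(4\ell\Delta)$ disjoint paths
in $J$. Replacing their first and last edges by the corresponding edges of $G$
gives the required connectors.
\end{proof}

The argument for (P4) is the reason for using bundles of size $\lambda$ instead
of pairs. The partner of a path in one round may be linked again later, at an
earlier position. With $\lambda$ partners, few paths lose all of them.

\subsection{Releasing the Prefixes}

For $A\subseteq L$, let $Z(A)$ be the union of the prefixes $P_a$ with $a\in A$
and the pieces adjacent to them. Let $N(A)$ be the set of hubs adjacent to
$Z(A)$.

\begin{lemma}\label{lem:release}
\begin{enumerate}
\item[(a)] If $|Z(L)|>n/2$, then the long paths, the short paths in $C$, and the
hubs, taken as one-vertex paths, form a separator.
\item[(b)] If $|Z(L)|\le n/2$ and $A\subseteq L$, then any family of disjoint
paths that covers both $N(A)$ and $V(Q)\setminus\bigcup_{a\in A}P_a$ is a
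separator.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), remove the stated paths and consider a component $K$ of what remains.
If $K$ avoids $Z(L)$, then $|K|<n/2$. Otherwise $K$ meets a piece
$D\subseteq Z(L)$, because the prefixes have been removed. By (P3), all
neighbors of $D$ have been removed too. So $K=D$, and $D$ lies in a component
of $F$, which has at most $n/2$ vertices.

For (b), the uncovered vertices lie in
$W=(V(F)\setminus N(A))\cup\bigcup_{a\in A}P_a$. By the definitions of $Z(A)$
and $N(A)$, no edge joins $Z(A)$ to $W\setminus Z(A)$. Thus every component of
$G[W]$ lies in $Z(A)\subseteq Z(L)$ or in $F$. In either case it has at most
$n/2$ vertices.
\end{proof}

Part (b) requires us to cover the hubs in $N(A)$. There may be more of them
than the number of connectors given by (P4), so we cannot always afford a new
path for each. Instead we give up a few long paths, after which most of the
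remaining hubs can serve as connectors.

\begin{lemma}\label{lem:hubs}
We can efficiently find $A\subseteq L$ with $|A|\ge7p/8$, and at least
$\frac23|N(A)|$ disjoint connectors. Each connector joins the prefixes of two
paths of $A$ and contains exactly one hub, which is in $N(A)$.
\end{lemma}

\begin{proof}
Start with $A=L$, and make two copies $c',c''$ of every hub $c$. For $a\in A$
and $x\in\{c',c''\}$, form the hyperedge $\{a,x\}$ if $P_a$ is adjacent to $c$.
Also form the hyperedge $\{a,D,x\}$ for each piece $D$ adjacent to both $P_a$
and $c$. By (P2) there are $O(\mu m)$ hyperedges. The hubs that occur in them
are exactly those of $N(A)$. Compute a maximal matching, and let $N_2$ be the
set of hubs with both copies matched.

If $|N_2|\ge\frac23|N(A)|$, we stop. For each $c\in N_2$, its two hyperedges
describe paths from two different prefixes to $c$, each being an edge or
passing through the piece in its hyperedge. Together they form a connector. No
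long path or piece is matched twice, so these connectors are disjoint.

Otherwise we remove from $A$ every matched path, and every path whose prefix is
adjacent to a matched piece. By (P2), this removes at most $2\mu|N(A)|$ paths.
Let $A'$ be the remaining set. A hyperedge of a path in $A'$ contains no matched
path and no matched piece, so by maximality its hub copy is matched. This
applies to both copies of each hub. Therefore $N(A')\subseteq N_2$, and
$|N(A')|<\frac23|N(A)|$. We repeat with $A'$ in place of $A$.

The process stops after $O(\log n)$ rounds, at the latest when $N(A)$ is empty.
By (P1), the total number of removed paths is at most
\[
2\mu|C|\sum_{t\ge0}(2/3)^t=6\mu|C|\le\frac{48\ell^3p}{\Lambda}=\frac p8.
\qedhere
\]
\end{proof}

\subsection{Reducing the Number of Paths}

\begin{proof}[Proof of Lemma~\ref{lem:step}]
Run Algorithm~\ref{alg:prefix}. If $|Z(L)|>n/2$, then
Lemma~\ref{lem:release}(a) gives a separator with $p+|C|\le2p$ paths.
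Otherwise compute $A$ by Lemma~\ref{lem:hubs}, and distinguish two cases. In
each case we perform some operations, and then add every hub of $N(A)$ that is
still uncovered as a one-vertex short path. The operations release only
vertices of prefixes of $A$, so the result is a separator by
Lemma~\ref{lem:release}(b).

If $|N(A)|\ge\theta p$, we perform the joins given by Lemma~\ref{lem:hubs}.
Then $d\ge\frac23|N(A)|\ge\frac23\theta p$ and $u=|N(A)|-d\le d/2$.

If $|N(A)|<\theta p$, we apply (P4) to $A$. We either drop at least $p/4$ paths
that equal their prefixes, or perform a join or an absorption for each
connector. In both cases $d+b\ge p/(4\ell\Delta)=128\ell\theta p$. Hence
$u<\theta p\le(d+b)/(128\ell)\le d/2+b/(128\ell)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sep}]
Start with the separator in which every vertex is a path. We show that a
separator with $k\ge20$ paths can be turned efficiently into one with at most
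$0.96k$ paths. Then $O(\log n)$ such phases prove the theorem.

At the start of a phase, declare $p_0=\lfloor k/4\rfloor\ge k/5$ paths long and
the others short. Apply Lemma~\ref{lem:step} repeatedly, keeping these roles,
as long as at least $p_0/2$ long paths remain. If outcome (a) occurs, we have
at most $2p_0\le k/2$ paths, and the phase ends.

Let $d,b,u$ now denote totals over the steps with outcome (b) so far. Give a
short path with $s$ vertices the potential $\lfloor\log_2s\rfloor+1$, which is
at most $\ell$. Each absorption lowers the total potential by at least one, and
each new short path raises it by one. Hence $b\le k\ell+u$, and
\[
u\le\frac d2+\frac{k\ell+u}{128\ell}\le\frac d2+\frac{k+u}{128},
\qquad\text{so}\qquad u\le\frac{64d+k}{127}.
\]
As $d\le p_0$, it follows that $d+b=O(k\ell)$. Each step adds at least
$\frac23\theta\cdot k/10$ to $d+b$. Thus the phase has
$O(\ell/\theta)=O(\log^6n)$ steps.

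If the phase ends because fewer than $p_0/2$ long paths remain, then
$d>p_0/2\ge k/10$. The number of paths is then at most
\[
k-d+u\le k-\frac{63d-k}{127}\le0.96k. \qedhere
\]
\end{proof}

\section{Depth-First Search}\label{sec:dfs}

\subsection{The Parallel Algorithm}

The step from separators to DFS trees is that of Aggarwal and
Anderson~\cite{AA}. We include it to show that it is efficient.

Call a rooted subtree $T$ of $G$ \defn{normal} if two conditions hold. First,
every edge of $G$ between vertices of $T$ joins a vertex to an ancestor.
Second, for every component $D$ of $G-V(T)$, the neighbors of $D$ in $T$ lie on
one root-to-leaf path. Let $x_D$ be the deepest of these neighbors.

Take any path in $D$ that starts at a neighbor of $x_D$, and hang it below
$x_D$. The resulting tree is again normal. Indeed, the new path and all
neighbors of $D$ in $T$ lie on one root-to-leaf path, and the other components
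are unaffected.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Compute a separator $Q$ by Theorem~\ref{thm:sep}, and let $T$ consist of the
root alone. Removing the root from $Q$ leaves at most $20$ paths. We maintain
that these \emph{remaining paths} cover exactly $V(Q)\setminus V(T)$.

While $G-V(T)$ has a component $D$ with more than $n/2$ vertices, do the
following. Since $Q$ is a separator, $D$ meets a remaining path, and so contains
all of that path. Using a spanning tree of $D$, walk from a neighbor of $x_D$
to the first vertex that lies on a remaining path. Continue along the larger
side of that path, and hang the whole walk below $x_D$. The tree stays normal,
and one remaining path loses at least half of its vertices. Hence the loop ends
after at most $20\ell$ iterations, each of which is efficient.

Now every component $D$ of $G-V(T)$ has at most $n/2$ vertices. For all of them
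in parallel, recursively compute a DFS tree of $G[D]$ rooted at a neighbor of
$x_D$, and hang it below $x_D$. An edge from $D$ to $T$ leads to $x_D$ or one of
its ancestors, and there are no edges between different components. So the
result is a DFS tree of $G$.

The recursion has at most $\ell$ levels, and the subproblems on one level are
vertex-disjoint. Each level therefore takes $\Ot(m)$ work and space and
polylogarithmic depth.
\end{proof}

\subsection{External Memory and Streams}

\begin{proof}[Proof of Theorem~\ref{thm:models}]
For (a), we use the simulation of Chiang et al.~\cite{Chiang}. It executes one
step of a PRAM with $N$ processors and $O(N)$ memory using $O(1)$ sorts and
scans of $O(N)$ items, and hence $O((1+N/B)\log N)$ I/Os. Our algorithm has
$N=\Ot(m)$ and polylogarithmically many steps.

For (b), we keep the paths, the tree $T$, the levels, the backbone, the links
and all vertex labels in memory. These have total size $\Ot(n)$. The algorithm
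looks at other edges only in the following subroutines, each of which takes one
pass.
\begin{itemize}
\item A spanning forest of a subgraph induced by a stored vertex set is found
by union-find. This gives all the components, cores and pieces that we use.
\item For each component in~\eqref{eq:inv} we collect the adjacent unlinked
terminals, and for each piece we collect the adjacent prefixes, with one
witness edge for each. These lists have length at most $\lambda$ and $\mu$,
respectively. The set $N(A)$ and the vertices $x_D$ are found in the same way.
\item Given these lists, each arriving edge determines the terminal--site pairs
or the hyperedges that it gives rise to. The maximal matching in
Lemma~\ref{lem:hubs} is computed greedily. Step 3 of Algorithm~\ref{alg:link}
keeps one pair for each terminal.
\item For Lemma~\ref{lem:bundles}, each site stores its distinct unbundled
neighbors seen so far, with witness edges. When it has $q$ of them, they become
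a bundle and are deleted from all lists. In version (b) the site is then
closed. At the end of the pass, every open site stores all its unbundled
neighbors, and there are fewer than $q$ of them. The memory used is $O(qn)$.
\end{itemize}
Each subproblem makes polylogarithmically many calls to these subroutines. The
subproblems on one level of the recursion are vertex-disjoint, so they share
their passes and together use $\Ot(n)$ memory.
\end{proof}

\section{Conclusion}

We have shown that a DFS tree of an undirected graph can be computed at the
cost of a spanning tree, up to polylogarithmic factors, in parallel, in external
memory and on streams. The algorithm joins paths inside the clusters of a
low-degree graph, and uses the few vertices that obstruct low degree as
connections of their own. Two questions remain. One is to reduce the
logarithmic factors far enough to make the method practical. The other is the
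directed case, where a DFS tree determines the vertices reachable from the
root. Even for reachability, the known algorithms with near-linear work have
polynomial depth on sparse graphs~\cite{JLS,ABPS}.

\appendix

\section{Maximal Matching in Hypergraphs}\label{sec:matching}

We prove Lemma~\ref{lem:matching} using Luby's method of conditional
expectations~\cite{Luby}. Let $q$ bound the size of a hyperedge. Let
$\mathcal E$ be the list of hyperedges disjoint from all those chosen so far,
and measure degrees in $\mathcal E$. It suffices to find efficiently a matching
in $\mathcal E$ that meets a fraction $\Omega(1/(q^2\log n))$ of $\mathcal E$.
Repeating this $O(q^2\log^2n)$ times then gives a maximal matching. In all our
applications $|\mathcal E|$ is polynomial in $n$.

Let $\delta(e)$ be the largest degree of a vertex of $e$. For some power of two
$D$, the set $\mathcal E'=\{e: D/2\le\delta(e)<D\}$ has size
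$\Omega(|\mathcal E|/\log n)$. A \emph{conflict} consists of two members of
$\mathcal E'$ and a vertex that they share. There are at most
$qD|\mathcal E'|/2$ conflicts. We color $\mathcal E'$ with $t$-bit strings,
where $2qD\le2^t<4qD$. We choose one bit of all the colors at a time, so that
each bit at least halves the number of monochromatic conflicts.

To choose a bit, give the hyperedges distinct identifiers of $O(\log n)$ bits.
Let the new bit of $e$ be the inner product, modulo $2$, of its identifier with
a seed $\sigma$. For a random $\sigma$, two distinct hyperedges receive the same
bit with probability $1/2$. We fix the bits of $\sigma$ in order, never
increasing the conditional expectation of the number of monochromatic conflicts.

This expectation is easy to compute. A currently monochromatic conflict
contributes $1/2$ if its two identifiers differ in an unfixed position.
Otherwise it contributes $1$ or $0$, according to whether the two partial inner
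products agree. Sort the incidences by vertex, current color, unfixed part of
the identifier, and partial inner product. The number of conflicts of each kind
then follows from the lengths of the runs.

After $t$ bits, at most $|\mathcal E'|/4$ conflicts are monochromatic. So at
least half of $\mathcal E'$ takes part in no monochromatic conflict. Among these
hyperedges, the largest color class is a matching of size at least
$|\mathcal E'|/(8qD)$. Each of its members has a vertex of degree at least
$D/2$. These vertices are distinct, and any hyperedge contains at most $q$ of
them. The matching therefore meets at least $|\mathcal E'|/(16q^2)$ members of
$\mathcal E$, as required. \qed

\begin{thebibliography}{99}\small

\bibitem{AA} A. Aggarwal and R. J. Anderson. A random NC algorithm for depth
first search. \emph{Combinatorica}, 8(1), 1988.

\bibitem{AV} A. Aggarwal and J. S. Vitter. The input/output complexity of
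sorting and related problems. \emph{Communications of the ACM}, 31(9), 1988.

\bibitem{AM} R. J. Anderson and E. W. Mayr. Parallelism and the maximal path
problem. \emph{Information Processing Letters}, 24(2), 1987.

\bibitem{ABPS} V. Ashvinkumar, A. Bernstein, M. Probst Gutenberg, and
T. Saranurak. Parallel reachability and shortest paths on non-sparse digraphs:
Near-linear work and sub-square-root depth. arXiv:2605.03892, 2026.

\bibitem{implicit} N. Ben-David, G. E. Blelloch, J. T. Fineman, P. B. Gibbons,
Y. Gu, C. McGuffey, and J. Shun. Implicit decomposition for write-efficient
connectivity algorithms. In \emph{IPDPS}, 2018. arXiv:1710.02637.

\bibitem{BGVW} A. L. Buchsbaum, M. Goldwasser, S. Venkatasubramanian, and
J. R. Westbrook. On external memory graph traversal. In \emph{SODA}, 2000.

\bibitem{CFHT} Y.-J. Chang, M. Farach-Colton, T.-S. Hsu, and M.-T. Tsai.
Streaming complexity of spanning tree computation. In \emph{STACS}, 2020.

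\bibitem{Chiang} Y.-J. Chiang, M. T. Goodrich, E. F. Grove, R. Tamassia,
D. E. Vengroff, and J. S. Vitter. External-memory graph algorithms. In
\emph{SODA}, 1995.

\bibitem{CFJ} B. Chor, M. Fellows, and D. Juedes. Linear kernels in linear time,
or how to save $k$ colors in $O(n^2)$ steps. In \emph{WG}, 2004.

\bibitem{DHIN} M. Dinitz, M. M. Halld\'orsson, T. Izumi, and C. Newport.
Distributed minimum degree spanning trees. In \emph{PODC}, 2019.

\bibitem{DP} R. Duan and S. Pettie. Connectivity oracles for graphs subject to
vertex failures. \emph{SIAM Journal on Computing}, 49(6), 2020.

\bibitem{FGT} S. Fenner, R. Gurjar, and T. Thierauf. Bipartite perfect matching
is in quasi-NC. In \emph{STOC}, 2016.

\bibitem{FR} M. F\"urer and B. Raghavachari. Approximating the minimum-degree
Steiner tree to within one of optimal. \emph{Journal of Algorithms}, 17(3), 1994.

\bibitem{GGQ} M. Ghaffari, C. Grunau, and J. Qu. Nearly work-efficient parallel
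DFS in undirected graphs. In \emph{SPAA}, 2023.

\bibitem{GPV} A. V. Goldberg, S. A. Plotkin, and P. M. Vaidya. Sublinear-time
parallel algorithms for matching and related problems. \emph{Journal of
Algorithms}, 14(2), 1993.

\bibitem{IJT} J. Iacono, R. Jacob, and K. Tsakalidis. Cache-oblivious priority
queues with decrease-key and applications to graph algorithms.
arXiv:1903.03147, 2019.

\bibitem{JaJa} J. J\'aJ\'a. \emph{An Introduction to Parallel Algorithms}.
Addison-Wesley, 1992.

\bibitem{JLS} A. Jambulapati, Y. P. Liu, and A. Sidford. Parallel reachability
in almost linear work and square root depth. In \emph{FOCS}, 2019.

\bibitem{KM} S. Khan and S. K. Mehta. Depth first search in the semi-streaming
model. In \emph{STACS}, 2019.

\bibitem{LS} Y. Long and T. Saranurak. Near-optimal deterministic vertex-failure
connectivity oracles. In \emph{FOCS}, 2022.

\bibitem{Luby} M. Luby. Removing randomness in parallel computation without a
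processor penalty. \emph{Journal of Computer and System Sciences}, 47(2), 1993.

\bibitem{Reif} J. H. Reif. Depth-first search is inherently sequential.
\emph{Information Processing Letters}, 20(5), 1985.

\bibitem{SV} Y. Shiloach and U. Vishkin. An $O(\log n)$ parallel connectivity
algorithm. \emph{Journal of Algorithms}, 3(1), 1982.

\bibitem{TV} R. E. Tarjan and U. Vishkin. An efficient parallel biconnectivity
algorithm. \emph{SIAM Journal on Computing}, 14(4), 1985.

\end{thebibliography}

\end{document}
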